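\documentclass{amsart}

\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cnj}[dfn]{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{exa}[dfn]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Ce}{\check C}
\newcommand{\eps}{\varepsilon}
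\newcommand{\rs}[1]{\langle#1\rangle}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{equation}{section}

\begin{document}

\title{On the depth of modules of covariants}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We express the local cohomology of a module of covariants of a connected reductive group in terms of the local cohomology along the nullcone of a maximal torus.
The formula lifts Weyl's integration formula to the level of complexes.
It holds for every representation and every equivariant module.

We deduce a combinatorial lower bound for the depth of any module of covariants and describe cases in which it is attained.
We also obtain a spectral sequence that computes coherent cohomology on a projective quotient from the quotient by a maximal torus.

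As an application, we prove Stanley's conjecture that modules of covariants of critical representations are Cohen--Macaulay.
Van den Bergh had proved this for strongly critical representations in the presence of a stable point.
\end{abstract}

\maketitle
\tableofcontents

\section{Modules of covariants and critical weights}\label{s:cov}

The question of which modules of covariants are Cohen--Macaulay goes back to \cite{Sta79} and \cite{Sta82}.
For nonabelian groups it was taken up in \cite{VdB91}, \cite{Bri93}, and \cite{VdB99}.

Let $G$ be a connected complex reductive group, $T\subseteq G$ a maximal torus with normalizer $N$, and $\ft\subseteq\fg$ their Lie algebras.
We denote by $W=N/T$ the Weyl group and by $\eps$ its sign character.
We fix a system $\Phi^+$ of positive roots and abbreviate
\[
\nu=|\Phi^+|=\tfrac12\dim G/T,\qquad
\rs{J}=\sum_{\alpha\in J}\alpha,\qquad
2\rho=\rs{\Phi^+},
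\]
where $J$ is any set of roots.
The irreducible representation of highest weight $\chi$ is denoted by $U_\chi$, and the $\mu$-weight space of a $T$-module $Q$ by $Q_\mu$.

Let $V$ be a representation of $G$ of dimension $d$.
We write $S=\CC[V]=\CC[x_1,\dots,x_d]$, where $x_i$ has weight $\beta_i$, and we set $\beta(b)=\sum_ib_i\beta_i$ for $b\in\QQ^d$.
Inequalities between such vectors, strict or not, are meant to hold in every coordinate.
The homogeneous maximal ideals $\fm\subseteq S^G$ and $\fm_T\subseteq S^T$ define the \emph{nullcones} $\cN_G\supseteq\cN_T$ in $V$.
A point of $V$ is \emph{stable} if its $G$-orbit is closed and its stabilizer is finite.

The \emph{module of covariants} of type $\chi$ is
\[
M(\chi)=\Hom_G(U_\chi,S).
\]
It is a finitely generated torsion free graded $S^G$-module.
Its depth is the least $i$ for which $H^i_\fm(M(\chi))\ne0$.
We give the zero module infinite depth and count it as Cohen--Macaulay.
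The ring $M(0)=S^G$ is Cohen--Macaulay by \cite{HR74}, but in general $M(\chi)$ is not.

For the torus $T$, the modules of covariants are the weight spaces $S_\mu$, and their local cohomology is known (see \cite{Sta82} and \cite{VdB93}).
Stanley combined his reciprocity law for their Hilbert series with Weyl's integration formula to obtain a reciprocity law for the Hilbert series of $M(\chi)$.
The hypothesis needed for this argument is the following (see \cite{Sta79} and \cite{VdB91}).

\begin{dfn}\label{d:crit}
A character $\mu$ of $T$ is \emph{critical} if there is an $a\in\QQ^d$ with $a\le0$ and $\beta(a)=\mu$ such that
\begin{equation}\label{e:crit}
b\in\ZZ^d,\quad\beta(b)=\mu,\quad b\ge a\quad\Longrightarrow\quad b\ge0.
\end{equation}
The representation $U_\chi$ is \emph{critical} if all weights of $U_\chi\otimes\bigwedge^\bullet(\fg/\ft)$ are critical.
\end{dfn}

\begin{cnj}[Stanley]\label{c:stanley}
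If $U_\chi$ is critical then $M(\chi)$ is Cohen--Macaulay.
\end{cnj}

For tori this is due to Stanley.
Every character in the set
\[
\Sigma=\Bigl\{\sum_ia_i\beta_i\Bigm|-1<a_i\le0\Bigr\}
\]
is critical.
Since $\Sigma$ is convex and $W$-stable, $U_\chi$ is critical as soon as $\chi+2\rho\in\Sigma$.
It is then called \emph{strongly critical}.
The following theorem from \cite{VdB91} covers a large part of the conjecture (see also \cite[\S4.4]{SV17}).

\begin{thm}[Van den Bergh]\label{t:vdb}
If $V$ has a stable point and $U_\chi$ is strongly critical then $M(\chi)$ is Cohen--Macaulay.
\end{thm}

To our knowledge, the general case of Conjecture~\ref{c:stanley} has remained open.
Outside the strongly critical range, the local cohomology of $M(\chi)$ is computed in \cite{VdB99} under a technical condition on the pair $(G,V)$.
The Cohen--Macaulay modules of covariants are classified for $\SL_2$ in \cite{VdB94} and \cite{Bro94}, and for $\SL_n$ acting on copies of $\CC^n$ in \cite{RWW14}.

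We shall show in Theorem~\ref{t:main} that Stanley's passage from $T$ to $G$ can be carried out on local cohomology itself, with no condition on $(G,V)$.
This leads to the depth bound in Theorem~\ref{t:depth}, which applies also when there are no strongly critical representations, and to a strong form of Conjecture~\ref{c:stanley} in Theorem~\ref{t:stanley}.
Theorem~\ref{t:vdb} is not used in the proofs.

\section{Maximal tori and unstable vectors}\label{s:top}

In this section, cohomology means sheaf cohomology with rational coefficients in the classical topology.
A superscript $\eps$ denotes the isotypic component of the sign character.
For $v\in V$, consider the sets
\[
Z_v=\{gT\in G/T\mid g^{-1}v\in\cN_T\},\qquad\Omega_v=(G/T)\smallsetminus Z_v.
\]
They are stable under the right action of $W$.
If $v\notin\cN_G$ then $\Omega_v=G/T$.
Our aim is to show that $H^*(\Omega_v)^\eps=0$ for all other $v$.
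This is a pointwise counterpart of Brion's theorem \cite{Bri91}, which identifies the equivariant cohomology of the $G$-semistable locus with the anti-invariant part of that of the $T$-semistable locus (see also \cite{ES89} and \cite{Mar00}).

Let $K\subseteq G$ be a maximal compact subgroup such that $T_K=K\cap T$ is a maximal torus of $K$.
We write $X=G/T$ and $X_K=K/T_K\subseteq X$.
Recall from \cite{Bor53} that $H^*(X_K)$ is the regular representation of $W$, and that
\begin{equation}\label{e:borel}
H^*(X_K)^W=H^0(X_K),\qquad H^*(X_K)^\eps=H^{2\nu}(X_K).
\end{equation}
Fix $K$-invariant inner products on $\fp=i\Lie K$ and on $V$, the latter Hermitian, and set $\fa=\fp\cap\ft$.
Any $\xi\in\fp$ acts on $V$ as a Hermitian operator.
We denote by $V^{\xi>0}$ and $V^{\xi\ge1}$ the sums of its eigenspaces with eigenvalues in the indicated range.
For $\lambda\in\fa$, the space $V^{\lambda>0}$ is stable under some Borel subgroup $B\supseteq T$, and $G=KB$.
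So the Hilbert--Mumford criterion reads
\begin{equation}\label{e:HM}
\cN_T=\bigcup_{\lambda\in\fa}V^{\lambda>0},\qquad\cN_G=K\cdot\cN_T.
\end{equation}
As $V$ has finitely many weights, we can choose $r>0$ such that the compact convex set
\[
\Pi(y)=\{\lambda\in\fa\mid|\lambda|\le r,\ y\in V^{\lambda\ge1}\}
\]
is nonempty for every $y\in\cN_T$.
It is empty for $y\notin\cN_T$.

The approach of \cite{VdB91} relies on convexity in the spherical building of $G$.
In its place we use the convexity of the norm function from \cite{KN79}.

\begin{lem}\label{l:convex}
For $v\in\cN_G$, the set
\[
\Xi=\{\xi\in\fp\mid|\xi|\le r,\ v\in V^{\xi\ge1}\}
\]
is compact and has the cohomology of a point.
\end{lem}

\begin{proof}
By \eqref{e:HM} and the choice of $r$, the set $\Xi$ is nonempty.
For $t>0$, consider the compact set
\[
\Xi_t=\{\xi\in\fp\mid|\xi|\le r,\ \|e^{-t\xi}v\|\le e^{-t}\|v\|\}.
\]
If $v=\sum_cv_c$ is the decomposition into eigenvectors of $\xi$ then
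\[
e^{2t}\|e^{-t\xi}v\|^2=\sum_ce^{2t(1-c)}\|v_c\|^2.
\]
This function of $t\ge0$ is convex and takes the value $\|v\|^2$ at $t=0$.
It is nonincreasing if $v\in V^{\xi\ge1}$ and unbounded otherwise.
Hence the sets $\Xi_t$ decrease as $t$ grows, and their intersection is $\Xi$.

The symmetric space $G/K$ is complete, simply connected, and of nonpositive curvature.
Its geodesics are the curves $s\mapsto ge^{s\eta}K$ with $\eta\in\fp$.
Along such a curve, the function $gK\mapsto\|g^{-1}v\|^2$ is a nonnegative combination of real exponentials, and hence convex.
The diffeomorphism $\fp\to G/K$, $\xi\mapsto e^{t\xi}K$, maps $\Xi_t$ onto the intersection of a sublevel set of this function with a closed ball of radius $tr$.
This intersection is nonempty and geodesically convex, so $\Xi_t$ is contractible.
The claim follows from the continuity of cohomology on decreasing families of compact sets \cite[Ch.~6, \S6]{Spa66}.
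\end{proof}

\begin{lem}\label{l:compact}
For $v\in\cN_G$, the restriction $H^*(X_K)^W\to H^*(Z_v\cap X_K)^W$ is bijective.
\end{lem}

\begin{proof}
By \eqref{e:borel}, we have to show that the target is $\QQ$, placed in degree $0$.
The map
\[
X_K\times\fa\to\fp,\qquad(kT_K,\lambda)\mapsto\Ad(k)\lambda,
\]
is proper, surjective, and invariant under the diagonal action of $W$.
The preimage of $\Xi$ is the compact set
\[
\widetilde Z=\{(kT_K,\lambda)\mid\lambda\in\Pi(k^{-1}v)\}.
\]
The first projection $\widetilde Z\to Z_v\cap X_K$ is $W$-equivariant and has nonempty convex fibers.
The fiber of $\widetilde Z/W\to\Xi$ over $\xi$ is the space of maximal tori of the centralizer $K_\xi$.
As $K_\xi$ is compact and connected, \eqref{e:borel} applies to it and shows that this fiber has the cohomology of a point.
Two applications of the Vietoris--Begle theorem \cite[Ch.~6, \S9]{Spa66} now give
\[
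H^*(Z_v\cap X_K)^W\cong H^*(\widetilde Z)^W\cong H^*(\widetilde Z/W)\cong H^*(\Xi),
\]
and we conclude by Lemma~\ref{l:convex}.
\end{proof}

It remains to pass from $X_K$ to $X$.
The compact submanifold $X_K$ has real codimension $2\nu$ in $X$.
Once it is oriented, its Thom class is a morphism
\[
\tau\colon\QQ_{X_K}\to\QQ_X[2\nu]
\]
in the derived category of sheaves on $X$.
The group $W$ preserves the complex orientation of $X$ and, by \eqref{e:borel}, acts on that of $X_K$ through $\eps$.
So it acts on $\tau$ through $\eps$.
Tensoring $\tau$ with a sheaf $\cF$ of $\QQ$-vector spaces yields Gysin maps
\[
\gamma_\cF\colon H^j(X_K,\cF|_{X_K})\to H_c^{j+2\nu}(X,\cF).
\]
They are natural in $\cF$ and compatible with long exact sequences.

\begin{lem}\label{l:gysin}
The maps $\gamma_\cF$ are bijective for $\cF=\QQ_X$ and for $\cF=\QQ_{Z_v}$.
\end{lem}

\begin{proof}
Let $B\supseteq T$ be a Borel subgroup.
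The projection $p\colon X\to G/B$ is a bundle with fiber $\CC^\nu$, and $X_K$ is the image of a smooth section.
Thus $Rp_!\tau$ is an isomorphism.
By the projection formula, $\gamma_\cF$ is bijective whenever $\cF$ is pulled back from $G/B$.
This settles the case of $\QQ_X$.
For $\QQ_{Z_v}$, it suffices to find a finite resolution by finite direct sums of such sheaves, where $B$ may vary from one summand to another.

The kernels of the nonzero weights of $V$ decompose $\fa$ into finitely many relatively open cones $\sigma$.
We orient these cones, giving those of top dimension $\ell=\dim\fa$ the same orientation.
The space $V^\sigma=V^{\lambda>0}$ is independent of $\lambda\in\sigma$, and
\[
Z^\sigma=\{gT\mid g^{-1}v\in V^\sigma\}
\]
is the preimage of a closed subset of $G/B$ for a suitable $B$.
If $\sigma'$ is a face of $\sigma$ then $Z^{\sigma'}\subseteq Z^\sigma\subseteq Z_v$.
The restriction maps, multiplied by the incidence numbers, define a complex
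\begin{equation}\label{e:cell}
0\to\QQ_{Z_v}\to\cC_\ell\to\cC_{\ell-1}\to\dots\to\cC_0\to0,\qquad
\cC_j=\bigoplus_{\dim\sigma=j}\QQ_{Z^\sigma}.
\end{equation}
The stalk of $\cC_\bullet$ at $gT$ is the cellular complex that computes the Borel--Moore homology of the open convex set
\[
\{\lambda\in\fa\mid g^{-1}v\in V^{\lambda>0}\}.
\]
By \eqref{e:HM}, this set is nonempty exactly if $gT\in Z_v$.
Its homology is then spanned by the sum of its $\ell$-dimensional cones.
Hence \eqref{e:cell} is exact.
\end{proof}

\begin{prp}\label{p:sign}
If $v\in\cN_G$ then $H^*(\Omega_v)^\eps=0$.
\end{prp}

\begin{proof}
As $W$ acts on $\tau$ through $\eps$, Lemma~\ref{l:gysin} identifies the restriction $H_c^*(X)^\eps\to H_c^*(Z_v)^\eps$ with the bijection in Lemma~\ref{l:compact}.
Therefore $H_c^*(\Omega_v)^\eps=0$.
Since $W$ preserves the orientation of the complex manifold $\Omega_v$, the claim follows by Poincar\'e duality.
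\end{proof}

\section{Local cohomology of invariants}\label{s:main}

By a \emph{$(\fg,N)$-module} we mean a $\fg$-module $Q$ with a compatible rational action of $N$.
Its relative Lie algebra cohomology $H^k(\fg,\ft;Q)$ is computed by the Chevalley--Eilenberg complex
\[
C^k(Q)=\Hom_T\bigl(\textstyle\bigwedge^k(\fg/\ft),Q\bigr),\qquad0\le k\le2\nu,
\]
on which $W$ acts (see \cite[Ch.~I]{BW00}).
For a bounded complex $Q^\bullet$ of $(\fg,N)$-modules, we denote by $\cK(Q^\bullet)$ the total complex of $C^\bullet(Q^\bullet)^\eps$.
The functor $\cK$ preserves short exact sequences and quasi-isomorphisms.

Nontrivial irreducible representations of $G$ have no relative cohomology, and $H^*(\fg,\ft;\CC)=H^*(X_K,\CC)$.
So for a rational $G$-module $Q$ we have
\begin{equation}\label{e:rational}
H^k(\fg,\ft;Q)=H^k(X_K,\CC)\otimes Q^G.
\end{equation}
Fix a generator of the line $\bigwedge^{2\nu}(\fg/\ft)$, on which $N$ acts through $\eps$.
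By \eqref{e:borel} and \eqref{e:rational}, it defines a natural quasi-isomorphism
\begin{equation}\label{e:weyl}
(Q^\bullet)^G[-2\nu]\to\cK(Q^\bullet)
\end{equation}
for every bounded complex $Q^\bullet$ of rational $G$-modules.

Now let $F$ be an \emph{equivariant module}, that is, an $S$-module with a compatible rational action of $G$.
Choose finite sets of homogeneous generators $\mathbf f$ of $\fm$ and $\mathbf u$ of $\fm_T$, the latter stable under $W$.
They define the augmented alternating \v Cech complexes
\[
\Ce_G(F)=\Bigl(F\to\bigoplus_{f\in\mathbf f}F_f\to\cdots\Bigr),\qquad
\Ce_T(F)=\Bigl(F\to\bigoplus_{u\in\mathbf u}F_u\to\cdots\Bigr),
\]
with $F$ in degree $0$.
We denote by $\Ce_G^+(F)$ and $\Ce_T^+(F)$ their subcomplexes in positive degrees.
Composites of these functors are understood as total complexes.

The terms of $\Ce_G(F)$ are equivariant modules.
The group $G$ does not act on $\Ce_T(F)$, but $\fg$ acts on each localization by the quotient rule, and $N$ permutes the localizations.
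So $\Ce_T(F)$ is a complex of $(\fg,N)$-modules.
Its cohomology $H^q_{\cN_T}(F)$ satisfies
\begin{equation}\label{e:weightspace}
H^q_{\cN_T}(F)_\mu=H^q_{\fm_T}(F_\mu).
\end{equation}

We shall need the following standard fact.

\begin{lem}\label{l:flat}
Let $L^\bullet$ be a complex of flat modules over a Noetherian ring $A$.
If $L^\bullet\otimes_Ak(\fq)$ is acyclic for all residue fields $k(\fq)$, then $L^\bullet\otimes_AF$ is acyclic for all $A$-modules $F$.
\end{lem}

\begin{proof}
The class of those $F$ for which $L^\bullet\otimes_AF$ is acyclic is closed under filtered unions.
If it contains two terms of a short exact sequence then it contains the third.
So it suffices to show that it contains $A/\fq$ for all primes $\fq$.
Suppose that $\fq$ is a maximal exception.
The cokernel of $A/\fq\to k(\fq)$ is a filtered union of iterated extensions of modules $A/\fq'$ with primes $\fq'\supsetneq\fq$.
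Thus it lies in the class, and then so does $A/\fq$, a contradiction.
\end{proof}

The next proposition is the algebraic form of Proposition~\ref{p:sign}.
The use of coefficients in $\CC[G]$ in its proof is borrowed from the construction of Zuckerman's functors (see \cite{KV95}).

\begin{prp}\label{p:acyclic}
For every equivariant module $F$, the complex
\[
\cL(F)=\cK\bigl(\Ce_T^+\Ce_G(F)\bigr)
\]
is acyclic.
\end{prp}

\begin{proof}
Let $G$ act on $G\times V$ by $h\cdot(g,y)=(gh^{-1},hy)$.
The projection $(g,y)\mapsto y$ makes $R=\CC[G\times V]$ an equivariant module.
The $G$-invariant map $(g,y)\mapsto gy$ makes $R$ a flat algebra over a second copy $S'$ of $S$.
For any $S'$-module $F'$, we regard $R\otimes_{S'}F'$ as an equivariant module through the actions of $G$ and $S$ on $R$.
As these actions are $S'$-linear, $\cL(R)$ is a complex of $S'$-modules and
\begin{equation}\label{e:basechange}
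\cL(R\otimes_{S'}F')=\cL(R)\otimes_{S'}F'.
\end{equation}
The terms of $\cL(R)$ are direct summands of finite sums of localizations of $R$, so they are flat over $S'$.

The action of $G$ on $F$ identifies the pullbacks of $F$ along the two maps $G\times V\to V$.
This gives an isomorphism of equivariant modules
\[
R\otimes_{S'}F\cong\CC[G]\otimes F,
\]
where $G$ acts diagonally on the right hand side.
Since $G$ is reductive, $F$ is a direct summand of this module.
By \eqref{e:basechange} and Lemma~\ref{l:flat}, it therefore suffices to show that $\cL(R\otimes_{S'}k)$ is acyclic when $k$ is an algebraic closure of a residue field of $S'$.

Let $v\in V(k)$ be the corresponding point.
Then $R\otimes_{S'}k=k[G]$, where $G$ acts by right translations and $s\in S$ acts as the function $g\mapsto s(g^{-1}v)$.
In particular, each $f\in\mathbf f$ acts as the constant $f(v)$.
If one of these constants is nonzero then $\Ce_G(k[G])$ is acyclic and we are done.

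Otherwise $v$ lies in the nullcone and $\Ce_G(k[G])=k[G]$.
The functions $gT\mapsto u(g^{-1}v)$, $u\in\mathbf u$, define principal open subsets of the affine $k$-variety $(G/T)_k$.
These subsets cover $\Omega_v$ and are permuted by $W$.
If $u$ is a product of elements of $\mathbf u$, then $C^\bullet(k[G]_u)$ is the complex of $T$-basic forms on the open subset $u\ne0$ of $G_k$.
This is the algebraic de~Rham complex of the image of that subset in $(G/T)_k$.
Hence $\cL(k[G])$ is the sign component of a \v Cech--de~Rham complex, shifted by one:
\[
H^{j+1}\bigl(\cL(k[G])\bigr)=H^j_{\mathrm{dR}}(\Omega_v/k)^\eps.
\]
The field $k$ is algebraically closed of characteristic $0$ and has the cardinality of $\CC$, so it is isomorphic to $\CC$ as an abstract field.
Such an isomorphism turns $(G_k,T_k,V_k,v)$ into complex data of the kind considered in Section~\ref{s:top}.
By Grothendieck's comparison theorem \cite{Gro66} and Proposition~\ref{p:sign}, the right hand side vanishes.
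\end{proof}

\begin{thm}\label{t:main}
Let $V$ be any representation of a connected reductive group $G$, and let $F$ be any equivariant module.
Then there are natural $S^G$-linear isomorphisms
\begin{equation}\label{e:main}
H^i_\fm(F^G)\cong H^{i+2\nu}\bigl(\cK(\Ce_T(F))\bigr),\qquad i\in\ZZ,
\end{equation}
which are homogeneous if $F$ is graded.
In particular, there is a spectral sequence
\begin{equation}\label{e:ss}
E_2^{k,q}=H^k\bigl(\fg,\ft;H^q_{\cN_T}(F)\bigr)^\eps\Longrightarrow H_\fm^{k+q-2\nu}(F^G).
\end{equation}
\end{thm}

\begin{proof}
Consider the surjections of complexes of $(\fg,N)$-modules
\[
\Ce_T(F)\longleftarrow\Ce_T\Ce_G(F)\longrightarrow\Ce_G(F).
\]
Every $f\in\fm$ vanishes on $\cN_T$, so $\Ce_T(F_f)$ is acyclic.
Hence the kernel $\Ce_T\Ce_G^+(F)$ of the left map is acyclic.
The kernel of the right map is $\Ce_T^+\Ce_G(F)$.
By Proposition~\ref{p:acyclic}, both maps therefore become quasi-isomorphisms under $\cK$.
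By \eqref{e:weyl}, $\cK(\Ce_G(F))$ is quasi-isomorphic to $\Ce_G(F)^G[-2\nu]$, and $\Ce_G(F)^G$ computes $H^*_\fm(F^G)$.
This proves \eqref{e:main}, and \eqref{e:ss} is a spectral sequence of the double complex $C^\bullet(\Ce_T(F))^\eps$.
\end{proof}

\begin{rmk}
For $F=\Hom(U_\chi,S)$, Theorem~\ref{t:main} gives a necessary and sufficient criterion: $M(\chi)$ is Cohen--Macaulay exactly if $\cK(\Ce_T(F))$ is exact in degrees less than $\dim S^G+2\nu$.
No knowledge of $G$-invariants is needed to write down this complex, since one can take for $\mathbf u$ the $W$-translates of the monomial generators of $S^T$.
We do not claim a closed formula for its cohomology in general.
\end{rmk}

The same argument applies to projective quotients.
It gives a counterpart, for the individual cohomology groups, of the index formula in \cite[Thm.~C]{Mar00}.
No smoothness or stability hypothesis is required.

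\begin{thm}\label{t:proj}
Let $Y\subseteq\PP(V)$ be a $G$-stable closed subscheme with semistable loci $Y_G^{\mathrm{ss}}\subseteq Y_T^{\mathrm{ss}}$, and let $\cF$ be a $G$-equivariant coherent sheaf on $Y$.
Then there is a spectral sequence
\[
E_1^{k,q}=\Hom_T\bigl(\textstyle\bigwedge^k(\fg/\ft),H^q(Y_T^{\mathrm{ss}},\cF)\bigr)^\eps
\Longrightarrow H^{k+q-2\nu}(Y_G^{\mathrm{ss}},\cF)^G.
\]
\end{thm}

\begin{proof}
Set $F=\bigoplus_{j\ge0}H^0(Y,\cF(j))$.
Since $\cL(F)$ and $\Ce_T\Ce_G^+(F)$ are acyclic, \eqref{e:weyl} yields quasi-isomorphisms
\[
\cK(\Ce_T^+(F))\simeq\cK(\Ce_T^+\Ce_G^+(F))[1]\simeq\cK(\Ce_G^+(F))\simeq\Ce_G^+(F)^G[-2\nu].
\]
The homogeneous parts of degree $0$ of $\Ce_T^+(F)[1]$ and $\Ce_G^+(F)[1]$ are the \v Cech complexes of $\cF$ for affine coverings of $Y_T^{\mathrm{ss}}$ and $Y_G^{\mathrm{ss}}$.
Now filter by $k$.
\end{proof}

\section{Depth of modules of covariants}\label{s:depth}

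For $F=\Hom(U_\chi,S)$, the weights $\mu$ whose local cohomology $H^q_{\fm_T}(S_\mu)$ enters \eqref{e:ss} are those in Definition~\ref{d:crit}.
The following lemma shows that a smaller set of weights controls the vanishing.

\begin{lem}\label{l:bgg}
Let $Q$ be a $(\fg,N)$-module such that $H^k(\fg,\ft;\Hom(U_\chi,Q))\ne0$.
Then $Q_{\chi+\rs J}\ne0$ for some $J\subseteq\Phi^+$ with $|J|\le k$.
\end{lem}

\begin{proof}
The group in question is $\Ext^k(U_\chi,Q)$ in the category of $\ft$-semisimple $\fg$-modules.
By \cite{BGG75}, $U_\chi$ has a resolution whose $j$th term is the sum of the Verma modules of highest weights $w(\chi+\rho)-\rho$, where $w\in W$ has length $j$.
So, for some $w$ of some length $j$, the group $\Ext^{k-j}(-,Q)$ is nonzero on the corresponding Verma module.
By Frobenius reciprocity, this group is the weight space of weight $w(\chi+\rho)-\rho$ in $H^{k-j}(\fn,Q)$, where $\fn$ is the sum of the positive root spaces.
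The latter cohomology is a subquotient of $\Hom(\bigwedge^{k-j}\fn,Q)$.
Hence $Q_\mu\ne0$ for some
\[
\mu=w(\chi+\rho)-\rho+\rs I,\qquad I\subseteq\Phi^+,\quad|I|=k-j.
\]
The set $A=I\cup-(\Phi^+\smallsetminus I)$ contains exactly one of any two opposite roots, and so does $w^{-1}A$.
Setting $J=w^{-1}A\cap\Phi^+$, we obtain
\[
w^{-1}(\rs I-\rho)=\tfrac12\rs{w^{-1}A}=\rs J-\rho.
\]
Thus $w^{-1}\mu=\chi+\rs J$, and this is a weight of $Q$ since $N$ acts on $Q$.
Finally,
\[
|J|=|A\cap w\Phi^+|\le|I|+|(-\Phi^+)\cap w\Phi^+|=k.\qedhere
\]
\end{proof}

\begin{thm}\label{t:depth}
For every finitely generated graded equivariant module $F$ and every dominant weight $\chi$,
\begin{equation}\label{e:depth}
\depth_{S^G}\Hom_G(U_\chi,F)\ge\min_{J\subseteq\Phi^+}\bigl(\depth_{S^T}F_{\chi+\rs J}+|J|\bigr)-\dim G/T.
\end{equation}
In particular, if $V$ has a stable point and $S_{\chi+\rs J}$ is Cohen--Macaulay for all $J\subseteq\Phi^+$, then $M(\chi)$ is Cohen--Macaulay.
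\end{thm}

\begin{proof}
Assume that $H^i_\fm(\Hom_G(U_\chi,F))\ne0$.
By \eqref{e:ss} applied to $\Hom(U_\chi,F)$, there are $k$ and $q$ with $k+q=i+2\nu$ and
\[
H^k\bigl(\fg,\ft;\Hom(U_\chi,H^q_{\cN_T}(F))\bigr)\ne0.
\]
By Lemma~\ref{l:bgg} and \eqref{e:weightspace}, there is a $J$ with $k\ge|J|$ and $q\ge\depth F_{\chi+\rs J}$.
This proves \eqref{e:depth}.

A stable point for $G$ is also stable for $T$.
If there is one, then
\begin{equation}\label{e:dim}
\dim S^G=d-\dim G=\dim S^T-2\nu.
\end{equation}
As the $S_\mu$ are torsion free over $S^T$, the second claim follows.
\end{proof}

For $F=S$, the right hand side of \eqref{e:depth} can be read off from the weights.
Let $\Delta$ be the simplicial complex of all $I\subseteq\{1,\dots,d\}$ such that $0$ is not in the convex hull of the $\beta_i$, $i\in I$.
Then $\cN_T$ is the zero set of the Stanley--Reisner ideal of $\Delta$.
Its local cohomology is $\ZZ^d$-graded and given by
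\begin{equation}\label{e:toric}
H^q_{\cN_T}(S)_b\cong\widetilde H_{d-q-|I|-1}(\lk_\Delta I,\CC),\qquad I=\{i\mid b_i\ge0\},
\end{equation}
where the right hand side is zero for $I\notin\Delta$ (see \cite[\S13.2]{MS05}).
So $\depth S_\mu$ is the least $q$ such that \eqref{e:toric} is nonzero for some $b\in\ZZ^d$ with $\beta(b)=\mu$.

There is a converse for weights $\chi$ at which only the extreme weight space can fail to be Cohen--Macaulay.

\begin{prp}\label{p:sharp}
Assume that $V$ has a stable point and that $S_\mu$ is Cohen--Macaulay for every weight $\mu$ of $U_\chi\otimes\bigwedge^\bullet(\fg/\ft)$ outside $W(\chi+2\rho)$.
Then
\[
H^i_\fm(M(\chi))\cong H^{i+\nu}_{\fm_T}(S_{\chi+2\rho})\qquad\text{for all }i<\dim S^G.
\]
In particular, $M(\chi)$ is Cohen--Macaulay if and only if $\depth S_{\chi+2\rho}\ge\dim S^T-\nu$, and otherwise equality holds in \eqref{e:depth} for $F=S$.
\end{prp}

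\begin{proof}
Set $e=\dim S^T$.
The weight $\chi+2\rho$ has trivial stabilizer in $W$.
It occurs exactly once in $U_\chi\otimes\bigwedge^\bullet(\fg/\ft)$, namely in exterior degree $\nu$.
So, for $q<e$, the complex $C^\bullet(\Hom(U_\chi,H^q_{\cN_T}(S)))$ is concentrated in degree $\nu$.
There it is a sum of copies of $H^q_{\fm_T}(S_{\chi+2\rho})$ which $W$ permutes simply transitively.
Hence, in the rows $q<e$ of \eqref{e:ss}, the only possibly nonzero terms are
\[
E_2^{\nu,q}\cong H^q_{\fm_T}(S_{\chi+2\rho}).
\]
Any differential that starts or ends in total degree less than $e$ joins two different columns within these rows, and thus vanishes.
The claims follow using \eqref{e:dim}.
\end{proof}

\section{Examples}\label{s:ex}

The first example shows that Theorem~\ref{t:depth} can detect all Cohen--Macaulay modules of covariants in cases where Theorem~\ref{t:vdb} detects none.

\begin{exa}
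Let $G=\SL_n$ and $V^*=(\CC^n)^{\oplus m}$ with $m>n\ge2$.
The matrices of rank $n$ are stable points.
A character of $T$ is represented by some $\mu\in\ZZ^n$, and
\[
S_\mu=\bigoplus_{j\in\ZZ}H^0\bigl((\PP^{m-1})^n,\mathcal O(\mu_1+j,\dots,\mu_n+j)\bigr).
\]
This module is Cohen--Macaulay exactly if none of these line bundles has intermediate cohomology.
By the K\"unneth formula, this means that the entries of $\mu$, arranged in increasing order, have no gap of size $m$ or more.
For $\mu=\chi+\rs J$, we have
\[
|\mu_s-\mu_{s+1}|\le\chi_s-\chi_{s+1}+n.
\]
So Theorem~\ref{t:depth} shows that $M(\chi)$ is Cohen--Macaulay if
\[
\chi_s-\chi_{s+1}<m-n,\qquad s=1,\dots,n-1.
\]
By the classification in \cite{RWW14}, these $(m-n)^{n-1}$ modules are all the Cohen--Macaulay ones.
On the other hand, $U_\chi$ is strongly critical only if $\chi_1-\chi_n<m-2n+2$, which never happens for $m\le2n-2$.
\end{exa}

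The inequality \eqref{e:depth} can be strict.

\begin{exa}
Let $G=\SL_2$ act on binary cubics.
Then $S^G$ is a polynomial ring in one variable, so each $M(\chi)$ is free and has depth $1$.
The weights $\beta_i$ are $\pm1$ and $\pm3$, and $\Delta$ consists of two disjoint edges.
By \eqref{e:toric}, $\depth S_\mu=2$ for $\mu\ge4$.
Thus the right hand side of \eqref{e:depth} is $0$ for $\chi\ge4$.
\end{exa}

The last example separates the hypotheses of Conjecture~\ref{c:stanley} and Theorem~\ref{t:vdb}.

\begin{exa}
Let $G=\SL_2\times\CC^*$.
Let $V^*$ have the weights $(1,1)$ and $(-1,1)$, each $m$ times, and a last weight $\beta_d=(0,-n)$ with $n\ge1$.
For $0\le j<m$, let $a$ have the entries $0$, $-j/m$, and $-j/n$ at these three kinds of weights.
Then $\beta(a)=(j,0)$.
If $b\ge a$ is integral with $\beta(b)=(j,0)$, then $b_1,\dots,b_{d-1}\ge0$ and $nb_d=b_1+\dots+b_{d-1}\ge0$.
So $(j,0)$ is critical, and by symmetry so is $(-j,0)$.
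But any $a\le0$ with $\beta(a)=(j,0)$ has $a_d\le-j/n$.
Hence $\Sym^j\CC^2$ is critical and not strongly critical whenever $n\le j+2<m$.
\end{exa}

\section{Stanley's conjecture}\label{s:stanley}

Conjecture~\ref{c:stanley} does not assume the existence of a stable point, so we cannot appeal to \eqref{e:dim}.
We shall instead show directly that the spectral sequence \eqref{e:ss} has a single nonzero term.
For the next two lemmas we assume that
\begin{equation}\label{e:positive}
\beta(c)=0\quad\text{for some }c\in\ZZ^d\text{ with }c>0,
\end{equation}
and we abbreviate $e=\dim S^T$ and $Q=H^e_{\cN_T}(S)$.
The first lemma is essentially Stanley's result for tori.
We include a proof since we need the multidegrees.

\begin{lem}\label{l:conic}
Let $\mu$ be critical.
Then $H^q_{\cN_T}(S)_\mu=0$ for $q\ne e$.
For $b\in\ZZ^d$ with $\beta(b)=\mu$, we have $\dim Q_b\le1$, and $Q_b=0$ unless $b<0$.
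\end{lem}

\begin{proof}
We may assume that $\beta(b^0)=\mu$ for some $b^0\in\ZZ^d$.
Let $a$ be as in Definition~\ref{d:crit}, and consider the lattices
\[
\Lambda=\ZZ^d\cap\ker\beta\subseteq\Lambda'=\Lambda+\ZZ\cdot(b^0-a),
\]
which have the same rank.
The normal semigroup ring $A=\CC[\Lambda'\cap\QQ^d_{\ge0}]$ is finite over $S^T=\CC[\Lambda\cap\QQ^d_{\ge0}]$.
By \eqref{e:crit} and since $a\le0$, the map $x^b\mapsto x^{b-a}$ identifies $S_\mu$ with the direct summand of $A$ that belongs to the coset $b^0-a+\Lambda$.

By the theorems of Hochster and Danilov--Stanley \cite[\S6.3]{BH98}, the local cohomology of $A$ is concentrated in degree $e$.
It has a homogeneous basis indexed by the negatives of the points of $\Lambda'$ in the relative interior of the cone $\ker\beta\cap\QQ^d_{\ge0}$.
By \eqref{e:positive}, this relative interior consists of the strictly positive vectors of $\ker\beta$.
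So $Q_b$ has dimension $1$ if $b<a$ and vanishes otherwise.
\end{proof}

Let $D$ be the Weyl algebra of $V$.
The $D$-module $\cE=H^d_{\{0\}}(S)$ is a rational $G$-module with basis $x^b$, $b<0$.
The module $Q$ is a $D$-module with a compatible action of $N$, and $\fg$ acts on it through $D$.
Let $Q'\subseteq Q$ be the sum of those $Q_b$ for which $b_i\ge0$ for some $i$.

\begin{lem}\label{l:quotient}
The subspace $Q'$ is a $(\fg,N)$-submodule of $Q$.
There is a representation $P$ of $W$ such that $Q/Q'\cong\cE\otimes P$ as $(\fg,N)$-modules, and $\dim P=\dim Q_b$ for all $b<0$.
\end{lem}

\begin{proof}
Computing $Q$ from a \v Cech complex of monomials, one sees that $x_i\partial_i$ acts on $Q_b$ as $b_i$, and that $\partial_iQ_b=0$ if $b_i=0$.
So $Q'$ is a $D$-submodule.
The quotient $Q/Q'$ is supported at the origin.
By Kashiwara's equivalence \cite[\S1.6]{HTT08}, evaluation gives an isomorphism
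\begin{equation}\label{e:kashiwara}
\cE\otimes P\to Q/Q',\qquad P=\Hom_D(\cE,Q/Q').
\end{equation}
On all of these modules, the $\ZZ^d$-grading is the eigenspace decomposition of the operators $x_i\partial_i$, so it is preserved by $D$-linear maps.
In particular, every $D$-linear map $Q\to\cE$ vanishes on $Q'$.
By \eqref{e:kashiwara}, $Q'$ is the common kernel of these maps, and hence it is $N$-stable.
Then \eqref{e:kashiwara} is $N$-equivariant.
As the elements of $P$ preserve multidegrees, $T$ acts trivially on $P$, and $\dim Q_b=\dim P$ for $b<0$.
\end{proof}

The weights $\chi+\rs J$, $J\subseteq\Phi^+$, are among those of $U_\chi\otimes\bigwedge^\bullet(\fg/\ft)$.
So the following theorem contains Conjecture~\ref{c:stanley}.

\begin{thm}\label{t:stanley}
Let $V$ be any representation of a connected reductive group $G$, and let $\chi$ be a dominant weight.
If $\chi+\rs J$ is critical for all $J\subseteq\Phi^+$, then $M(\chi)$ is Cohen--Macaulay.
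In particular, Stanley's conjecture holds.
\end{thm}

\begin{proof}
We may assume that $M(\chi)\ne0$.

We first reduce to the case \eqref{e:positive}.
Let $I_0$ be the set of those $i$ for which $\beta_i$ lies in the largest linear subspace of the convex cone spanned by $\beta_1,\dots,\beta_d$.
The $\beta_i$ with $i\in I_0$ satisfy a linear relation with positive integer coefficients.
Moreover, there is a $\lambda\in\fa$ with $\beta_i(\lambda)=0$ for $i\in I_0$ and $\beta_i(\lambda)>0$ for $i\notin I_0$.
Since the set of weights is $W$-stable, we may replace $\lambda$ by its average over $W$.
Then $\lambda$ is central in $\fg$.
Its eigenvalues on $S$ are nonnegative, and its kernel $S_0=\CC[x_i\mid i\in I_0]$ is the coordinate ring of a representation of $G$.
As $M(\chi)\ne0$, we have $\chi(\lambda)\ge0$.
If $a$ is as in Definition~\ref{d:crit} for $\mu=\chi+\rs J$, then
\[
\chi(\lambda)=\mu(\lambda)=\sum_{i\notin I_0}a_i\beta_i(\lambda)\le0.
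\]
Hence $\chi(\lambda)=0$, and $a_i=0$ for $i\notin I_0$.
It follows that $S^G=S_0^G$, that $M(\chi)=\Hom_G(U_\chi,S_0)$, and that $\mu$ is critical for $S_0$.
Replacing $S$ by $S_0$, we may thus assume \eqref{e:positive}.

Now consider \eqref{e:ss} for $F=\Hom(U_\chi,S)$.
By Lemma~\ref{l:conic}, none of the weights $\chi+\rs J$ occurs in $Q'$, or in $H^q_{\cN_T}(S)$ for $q\ne e$.
By Lemma~\ref{l:bgg}, the spectral sequence is therefore concentrated in the row $q=e$, and in this row we may replace $Q$ by $Q/Q'$.
Using Lemma~\ref{l:quotient} and \eqref{e:rational}, we obtain
\begin{equation}\label{e:final}
H^i_\fm(M(\chi))\cong\Hom_G(U_\chi,\cE)\otimes\bigl(H^{i+2\nu-e}(X_K,\CC)\otimes P\bigr)^\eps.
\end{equation}
The left hand side is nonzero for some $i$.
So $P\ne0$, and $\chi$ is a weight of $\cE$, that is, $\chi=\beta(b)$ for some integral $b<0$.
Since $\chi$ is critical, Lemmas~\ref{l:conic} and \ref{l:quotient} show that $\dim P=1$.
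The one-dimensional representation $\eps\otimes P^*$ occurs exactly once in the regular representation $H^*(X_K,\CC)$ of $W$.
Hence \eqref{e:final} is nonzero for exactly one $i$, and $M(\chi)$ is Cohen--Macaulay.
\end{proof}

\end{document}
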